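\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\dD}{\partial\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Special Lagrangian Sections of Calabi-Yau Hypersurfaces\\ near the Large Complex Structure Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
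\maketitle

\begin{abstract}
We study the Dwork pencil of Calabi-Yau hypersurfaces in $\PP^{n+1}$, with the Ricci-flat metrics, near the large complex structure point $t=0$. We prove that the positive real locus continues as an embedded special Lagrangian sphere while $\arg t$ runs over an interval of length proportional to $\log(1/|t|)$. So its images under the monodromy, which are the sections of the torus fibration that mirror symmetry assigns to line bundles, have exactly special Lagrangian representatives. Their phases become dense, and their translates by the symmetries of the pencil span the primitive homology. The main step is a regularity theorem for the Ricci-flat metric along every stratum of the discriminant.
\end{abstract}

\section{Introduction}

The picture of mirror symmetry proposed by Strominger, Yau and Zaslow \cite{SYZ} involves two kinds of special Lagrangian submanifolds. The fibers of a torus fibration should be the points of the mirror, and its sections should be the line bundles \cite{LYZ}. For hypersurfaces in toric varieties Zharkov \cite{Z} constructed both topologically. He found a torus fibration over a sphere, took the positive real locus as the zero section, and showed that the monodromy is the translation by a second section. The problem he left open was to make this picture special Lagrangian.

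For the fibers much is now known. Li \cite{L1} obtained special Lagrangian torus fibrations on almost all of the volume for the Dwork (or Fermat) pencil. After the extension \cite{HJMM}, this was proved for all polarized maximal degenerations by Li \cite{L3} and Blum and Liu \cite{BL}. These theorems describe the metric away from the discriminant. A section cannot stay there: on a threefold it passes over every edge and every vertex of the discriminant graph.

For K3 surfaces one can use hyperk\"ahler rotation and the gluing construction of \cite{GW}. For threefolds there are local models \cite{L4}, but we know of no gluing theorem, and the only special Lagrangian sections of a Ricci-flat quintic that we know in the literature are components of real loci. Other special Lagrangian spheres have been constructed near a nodal variety \cite{HS} and in the adiabatic limit of a K3 fibration \cite{CL}.

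We construct the sections for the Dwork pencil
$$X_t=\{z_1\cdots z_{n+2}=t(z_1^{n+2}+\dots+z_{n+2}^{n+2})\}\subset\PP^{n+1},\qquad n\ge2 .$$
The main result, Theorem \ref{main}, is the following. \emph{Fix $\lambda_0<\pi/(2\log n)$. If $\re\tau$ is large and $|\im\tau|\le\lambda_0\re\tau$, then $X_{e^{-\tau}}$ with its Ricci-flat metric contains a smooth embedded special Lagrangian sphere $L_\tau$ of phase $n\arg\tau+o(1)$. It depends smoothly on $\im\tau$, and it is the positive real locus when $\tau$ is real.} Replacing $\tau$ by $\tau+2\pi\ii k$ does not change the hypersurface. So a single $X_t$ contains on the order of $\log(1/|t|)$ special Lagrangian sections, in the Hamiltonian isotopy classes of the successive monodromy images of the zero section. For the quintic, $625$ translates of these spheres span $H_3(X_t,\mathbb Q)$. We do not construct the singular fibers, so the existence of a global special Lagrangian fibration is not settled here. The proof also uses the permutation symmetry of the pencil.

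The cubic curve shows what the sections should be. It is close to the flat torus $\C/(2\pi\ii\Z+3\tau\Z)$, where the coordinate $\zeta=x+\ii\theta$ is the logarithm of a monomial. Write $\tau=s(1+\ii\lambda)$. The line
$$\zeta=(1+\ii\lambda)x,\qquad x\in\R,$$
closes up to a geodesic, which gains three fibers when $\tau$ increases by $2\pi\ii$. In any dimension the same formula, with $x\in\R^n$, defines a special Lagrangian of phase $n\arctan\lambda$ for \emph{every} semi-flat Calabi-Yau metric. The whole difficulty is therefore at the discriminant, where the metric is not semi-flat.

The simplest model there is $uv=1+w$. Two circles lie over the base: one rotates $w$, and the other rotates $u$ and $v$ in opposite directions. The singular point has $w=-1$, while our section crosses the discriminant at $w=1$. In the Ooguri-Vafa metric the first circle becomes long and the second becomes short. The section is then far from the singular point, and the metric around it is almost flat on the scale of the long circle. We prove that the actual Ricci-flat metric behaves in this way along every stratum, in every dimension, without constructing any local model.

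In section 2 we show that the ratio of the two lengths tends to zero for the limiting real Monge-Amp\`ere potential. Section 3 carries this information from the scale of the base down to the scale of the fibers, using harmonic functions. In section 4 we correct the approximate section, which is possible because its error is concentrated in codimension two. Section 5 treats the monodromy.

\section{The Dwork pencil and its limit potential}

Put $N=n+2$, $P=\sum z_i^N$, $t=e^{-\tau}$ and $\tau=s(1+\ii\lambda)$, and write $X=X_t$. The letters $c,C$ denote positive constants independent of $s$, the sign $\asymp$ means equality up to such factors, and $o(1)$ refers to $s\to\infty$. Let $V=\R^N/\R(1,\dots,1)$, with the standard generators $e_i$, and let $\Log z=(x_i)$, where $x_i=\log|z_i|$.

For each $j$ put $\eps_j=Ntz_j^{N-1}/\prod_{i\ne j}z_i$. We call the set where $z_i\ne0$ for all $i\neq j$ and $|\eps_j|<1/2$ the \emph{chart $j$}. Forgetting $z_j$ embeds it as an open subset of $(\C^*)^n$; injectivity follows by subtracting the equations of two points with the same image. The logarithms of the other coordinates give a multivalued coordinate $\zeta^{(j)}\in(V/\R e_j)\otimes\C$, with real part $x^{(j)}$. The tori $x^{(j)}=\mathrm{const}$ are the \emph{fibers}. The residue form is $\Omega=\pm(1-\eps_j)^{-1}d\zeta^{(j)}_1\wedge\dots\wedge d\zeta^{(j)}_n$ in a lattice basis. Note that
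\begin{equation}\label{epsj}
|\eps_j|\le N|t|\ \text{ if $z_j$ is the smallest coordinate},\qquad \eps_j=Nz_j^N/P\ \text{ if }P\ne0 .
\end{equation}

Let $g$ be the Ricci-flat K\"ahler metric in a multiple of the hyperplane class, scaled so that its Hermitian matrix in the chart $j$ has determinant $|1-\eps_j|^{-2}$. Permutations of the coordinates are isometries. The volume is $\asymp s^n$. So the K\"ahler form is $\omega=\sigma\,dd^c\Phi$ with $\sigma\asymp s$, where $\Phi$ is a function on the cone over $X$ and $\Phi(\mu z)=\Phi(z)+\log|\mu|$.

We use the standard scale invariant consequences of $\mathrm{Ric}\ge0$, for which see \cite{PL,SC}. They are volume doubling, the Cheng-Yau gradient estimate, the mean value inequality for nonnegative subharmonic functions with any positive exponent, and the weak Harnack inequality. The last one says that if $\psi\ge0$ has Laplacian at most $K\geq 0$ on the ball $B(p,2r)$, then its mean over $B(p,r)$ is at most $C(\inf_{B(p,r)}\psi+Kr^2)$.

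The base of the fibration and its dual are
$$\dD=\Big\{b\in V:\ N\max b_i-\sum b_i=1\Big\},\qquad \dD^\vee=\Big\{\alpha\in\R^N:\ \sum\alpha_i=1,\ \min\alpha_i=0\Big\}.$$
For $b\in\dD$ let $I(b)$ and $J(b)$ be the sets of indices where $b_i$ is largest and smallest, respectively. The \emph{discriminant} $S\subset\dD$ is the set where both have at least two elements. It lies in the cone $S'\subset V$, of codimension two, where two disjoint pairs of coordinates agree. We will use the following known result.

\begin{thm}[\cite{AHJMM,HJMM,L2}]\label{known}
There is a continuous symmetric function $u^*$ on $\dD^\vee$ such that $u(x)=\max_{\alpha\in\dD^\vee}(\langle\alpha,x\rangle-u^*(\alpha))$ has these properties.

{\rm(a)} For $b\in\dD$ the maximum is attained at a unique $\alpha(b)$, and $\alpha:\dD\to\dD^\vee$ is a homeomorphism. The coordinate $\alpha_i(b)$ vanishes exactly for $i\in J(b)$, and is largest exactly for $i\in I(b)$.

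{\rm(b)} On each facet $u$ is strictly convex and $C^1$ up to the boundary. It is smooth in the interior, with constant Hessian determinant, and its gradient maps the facet onto a convex polytope.

{\rm(c)} After adding constants to $\Phi$, we have $\Phi(z)/s-u(\Log z/s)\to0$ uniformly on $X_t$ as $t\to0$.
\end{thm}

Parts (a) and (b) are Theorems A and B of \cite{AHJMM} and their proofs. By Theorem A of \cite{HJMM} and its proof, $u$ defines the non-Archimedean Calabi-Yau metric. Part (c) is then the $C^0$ convergence theorem \cite[Theorem 1.2]{L2}.

Put $s'=s-\log N$. On $X$ we have $N\max x_i-\sum x_i\ge s'$. So there is a unique point $\pi(z)\in\dD$ with coordinates $\max(x_i/s',y)$ for some number $y$. Only coordinates in $J(\pi(z))$ are raised, so $u(\pi(z))=u(x/s')$ by (a) and the monotonicity of $u$. Define
$$D(b,b')=u(b')-\langle\alpha(b),b'\rangle+u^*(\alpha(b)).$$
This is continuous and nonnegative on $\dD\times\dD$, and it vanishes only on the diagonal.

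\begin{lemma}\label{cont}
For every $\epsilon>0$ there is $c>0$ such that, for large $s$, the map $\pi$ varies by less than $\epsilon$ on each ball of radius $cs$. Moreover there is $c=c(n)$ with the following property. If $b\in\dD$, $\epsilon$ is small and $\pi(p)\to b$, then $D(b,\pi)\le\epsilon$ on $B(p,c\sqrt\epsilon\,s)$ for large $s$.
\end{lemma}
\begin{proof}
Let $\psi_b=(\Phi-\langle\alpha(b),x\rangle)/s'+u^*(\alpha(b))+o(1)$, a function $X\to(-\infty,\infty]$. By (c) the constant $o(1)$ can be chosen so that $\psi_b\ge D(b,\pi)$, with equality up to $o(1)$ where $J(\pi)\subset J(b)$. The Laplacian of $\psi_b$ is at most $C/s^2$, and it is constant off the divisors $z_i=0$, $i\notin J(b)$.

If $\dist(z,z')\le r$, the weak Harnack inequality bounds the mean of $\psi_{\pi(z)}+\psi_{\pi(z')}$ over $B(z,r)$ by $Cr^2/s^2+o(1)$. So $D(\pi(z),b'')+D(\pi(z'),b'')$ obeys this bound for some $b''$, which gives the first claim. In particular, for small $r/s$ the ball $B(p,2r)$ misses the divisors $z_i=0$, $i\notin J(b)$. Harnack's inequality then gives $\psi_b\le Cr^2/s^2+o(1)$ on $B(p,r)$.
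\end{proof}

Now fix $b\in S$, write $I=I(b)$ and $J=J(b)$, and choose $a\in I$. The facet on which $b_a$ is largest has direction
$$H=\Big\{v\in\R^N:\ v_a=0,\ \sum v_i=0\Big\}.$$
This space maps isomorphically onto each $V/\R e_j$, $j\ne a$, preserving the lattices. It also maps isomorphically onto $W=V/\R\sum_{j\in J}e_j$. Let $Q$ be a Euclidean norm on $H$ and $Q^*$ the dual norm. We call $Q$ \emph{unimodular} if the lattice has covolume one. Regarding the coordinates $x_i$ as covectors on $H$, put
$$\ell(Q)=\max_{i,j\ne a}Q(e_i-e_j),\quad \ell_J(Q)=\max_{j,j'\in J}Q(e_j-e_{j'}),\quad \nu(Q)=\max_{i\in I}Q^*(x_i),\quad q(Q)=\ell_J\nu .$$
We have $Q^*(x_i)\ge1/\ell$ for $i\ne a$, so $\ell_J\le q\ell$. The number $q$ is the ratio of lengths described in the introduction.

\begin{prop}\label{blow}
For a sequence $\epsilon\to0$ there are unimodular norms $Q_\epsilon$ on $H\cong W$, with $q(Q_\epsilon)\to0$, such that $D(b,b')\le\epsilon$ implies $Q_\epsilon(b'-b)\le C\sqrt\epsilon$ in $W$. Here $C=C(n)$.
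\end{prop}
\begin{proof}
Near $b$ use the image $v\in W$ of $b'-b$ as a coordinate on $\dD$, and put $U(v)=D(b,b')$. The group $\mathfrak S_I\times\mathfrak S_J$ preserves $U$. Write $W=W'\oplus W''$, where $W'$ is fixed by $\mathfrak S_J$ and $W''$ is spanned by the $e_j$, $j\in J$. Let $k=\dim W''$.

\emph{The norms.} Let $K$ be the projection of $\{U\le\epsilon\}$ to $W'$, and let $r$ be the maximum of $|v''|$ on $\{U\le\epsilon\}$. For $j\in J$, the coordinate $b'_j$ is a convex function of the others and $U$ is nondecreasing in it. So $U$ is convex in the other coordinates, and $K$ is convex. The part of $\{U\le\epsilon\}$ in our facet is convex and $\mathfrak S_J$-invariant. It projects onto a fraction $1/|I|$ of $K$, and it contains a translate of a ball of radius $cr$ in $W''$. A convex set on which a convex function of constant Hessian determinant oscillates by at most $\epsilon$ has volume at most $C\epsilon^{n/2}$. Hence $\vol(K)r^k\le C\epsilon^{n/2}$. Let $Q_\epsilon$ be the unimodular multiple of the norm given by the John ellipsoid of $(K-K)\times\{|v''|\le r\}$. It is invariant under $\mathfrak S_I\times\mathfrak S_J$ and satisfies the required bound.

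\emph{Monotonicity.} We use a Gaussian form of the monotonicity formula of Collins and Tong \cite{CT}. Restrict $U$ to the facet. Let $w=\nabla U$, let $G$ be the Hessian of $U$, and let $U^*\ge0$ be the Legendre transform on the image polytope. Put
$$\Theta=\langle v,w\rangle=U+U^*,\qquad E=\langle Gv-w,G^{-1}(Gv-w)\rangle .$$
Integration along rays from $0$ in the facet gives $n\int e^{-\beta\Theta}\ge\beta\int(\Theta+\langle v,Gv\rangle)e^{-\beta\Theta}$. In the image it gives the same inequality with $\langle w,G^{-1}w\rangle$, because $dw$ is a constant multiple of $dv$. Adding the two, we find that $\mathcal M(\beta)=\beta^{n/2}\int e^{-\beta\Theta}dv$ satisfies
$$\beta\mathcal M'(\beta)\ge\tfrac14\beta^{n/2+1}\int Ee^{-\beta\Theta}dv .$$
By the volume bound $\mathcal M$ is bounded. So the right side tends to $0$ along a sequence $\beta=1/\epsilon\to\infty$.

\emph{The blow-up.} Along this sequence divide $U$ by $\epsilon$, and make the equivariant positive change of variables that turns $Q_\epsilon/\sqrt\epsilon$ into a fixed invariant norm. It preserves the tangent cone $\mathcal C=\{v_i\le v_a,\ i\in I\}$ of the facet. Extend $U$ and $U^*$ by $+\infty$ outside their polytopes. Now
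$$U\ge|v|/C-1,\qquad \int e^{-U}\ge\int e^{-\Theta}\ge c,\qquad\int Ee^{-\Theta}\to0 .$$
So the epigraphs subconverge to that of a convex function $U_\infty$, whose domain has nonempty interior $O$. A small ball in $O$ is mapped by $\nabla U$ to a bounded set of fixed measure on which $U^*\le C$. The convex set $\{U^*\le C\}$ contains this set and has bounded volume, so it is bounded. Thus $U^*\geq |w|/C-C$, and $U^*$ has a limit $U^*_\infty$ of the same kind.

On compact subsets of $O$ the function $\Theta$ is bounded and $G$ is bounded in $L^1$. Hence $\nabla(\Theta-2U)=Gv-w\to0$ in $L^1_{loc}(O)$. So $U_\infty$ is homogeneous of degree two on its domain, up to a constant, and therefore grows superlinearly. The same holds for $U_\infty^*$. By Legendre duality $U$ and $U^*$ are then locally uniformly bounded and Lipschitz on their polytopes. It follows that the domain of $U_\infty$ is all of $\mathcal C$, and that the constant is $U_\infty(0)=0$. It also follows that $w=\nabla U_\infty$ carries Lebesgue measure to a multiple of Lebesgue measure on the domain $\mathcal C^*$ of $U^*_\infty$, with $U_\infty(v)=U^*_\infty(w)$.

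Since $\mathcal C$ is invariant under translation by $W''$, integration by parts gives $\int_{\mathcal C}(k-\langle v'',w''\rangle)e^{-U_\infty}=0$. In the variable $w$ this says that the vector field $w''e^{-U^*_\infty}$ has zero flux through $\partial\mathcal C^*$. But $\mathcal C^*$ is convex and $\mathfrak S_J$-invariant, so it is stable under shrinking $w''$, and this field never points inward. So it is tangent to the boundary. Then $\mathcal C^*$ is stable under dilating $w''$, and by symmetry it contains $(W'')^*$.

Finally take $i\in I\setminus\{a\}$ and $j\in J$. The vector $e_i-e_a-Ne_j$ is tangent to the facet, and its pairing with $w$ is $\alpha_i(b')-\alpha_a(b')-N\alpha_j(b')\le0$. Normalize it to unit length and pass to the limit. The limit is nonpositive on $(W'')^*$, so it lies in $W'$. This means $Q_\epsilon(e_j)/Q_\epsilon(e_i-e_a)\to0$. By the invariance under the transposition $(ia)$ we have $Q_\epsilon(e_i-e_a)Q_\epsilon^*(x_i)=2$. So $q(Q_\epsilon)\to0$.
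\end{proof}

For reference, here is the notation that recurs below.

\smallskip
$\dD$ the base, $S$ its discriminant, $S'\supset S$ a cone of codimension two;

$I$, $J$ the largest and the smallest indices at a point $b\in S$, and $a\in I$;

$\zeta^{(j)}$, $x^{(j)}$ the logarithmic coordinate in the chart $j$ and its real part;

$H$ the space in which the charts are compared, $Q$ a norm on it;

$\ell$ the length of the longest circle of a fiber, $\ell_J$ that of the short circles;

$\nu$ the size of the covectors $x_i$, $i\in I$, and $q=\ell_J\nu$.

\section{The metric near the discriminant}

Fix $c_0\in(0,1)$; the constants may depend on it. Call $z\in X$ \emph{good} if $|P|\ge2c_0\max|z_i|^N$. Call a metric ball \emph{regular} if one of the following holds throughout it:

\smallskip
(i) for some fixed $j$, $|z_j|<c_0|z_i|$ for all $i\ne j$;

(ii) $|P|>c_0\max|z_i|^N$.
\smallskip

\noindent Let $\rho(z)$ be the supremum of the radii $r\le c_1s$ of regular balls centered at $z$, or $0$ if there are none. It is a $1$-Lipschitz function. Let $j(z)$ denote any index with $|z_j|\le c_0^{-1}\min|z_i|$. By Lemma \ref{cont} and \eqref{epsj}, we can take $c_1$ so small that these balls lie in the chart $j(z)$, with $|\eps_j|\le e^{-cs}$.

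We extend each norm $Q$ to a Hermitian norm with real matrix, and we compare $g$ with $Q$ as norms. Suppose that $g\asymp Q$ on a regular ball of radius $r$. Then the chart covers a $Q$-ball of radius $cr$. By the Evans-Krylov and Schauder estimates, on a smaller ball the $k$-th derivatives of $g$ are $O(r^{-k})$ when measured by $Q$. Suppose also that $\ell(Q)\le c'r$, so that this ball contains whole fibers. Since $\omega$ is exact on the chart, $\im g$ has mean zero over each fiber. By periodicity, for every $k$,
\begin{equation}\label{real}
\im g=O\big((\ell/r)^k\big),
\end{equation}
together with its derivatives on the scale $r$.

For a good point $p$ let $Q_p$ be the norm given by $g(p)$ on the real vectors of the chart $j(p)$, and let $\ell(p)=\ell(Q_p)$. Our aim is to prove that $\ell(p)\le C\rho(p)$, and that $g$ is almost flat on the scale $\rho(p)$ whenever $\rho(p)=o(s)$.

Until Theorem \ref{metric} we consider a sequence $s\to\infty$ and good points $p$ with $\pi(p)\to b\in S$. We may assume that $z_a$ is the largest coordinate of $p$, and we set $z_a=1$. We work over a small neighborhood of $b$. There $z_i\ne0$ for $i\notin J$, the coordinates outside $I$ are $O(e^{-cs})$, and those in $J$ are exponentially smaller than all the others. The \emph{charts of a regular ball} will mean the chart $j$ in case (i), and all the charts $j\in J$ in case (ii). Put $f=\log|P|$, so that
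$$\sum x_i=f-s,\qquad x^{(j)}=x-fe_j .$$
Thus all the $x^{(j)}$ take values in one translate of $H$, which we do not distinguish from $H$.

A covector $\ph\in H^*$ has a unique expression $\sum_{i\neq a}\ph_ix_i$ with $\min_{j\in J}\ph_j=0$. Then $0\le\ph_j\le\ell_JQ^*(\ph)$ for $j\in J$, and the function $\hat\ph=\sum\ph_i\log|z_i|$ is subharmonic. We say that $(R,Q)$ is \emph{controlled} if $R\le c_1s$, the ball $B(p,R)$ lies over our neighborhood, $Q$ is unimodular, $\ell(Q)\le R$, $q(Q)\le1$, and
$$\hat\ph-\hat\ph(p)\le AR\,Q^*(\ph)\quad\text{on }B(p,R),\text{ for all }\ph\in H^* .$$
The constant $A=A(n)\ge3$ is fixed by the next lemma.

\begin{lemma}\label{start}
For every $\eta>0$ there are $c>0$ and a norm $Q$ with $q(Q)\le\eta$, both independent of $s$, such that $(cs,Q)$ is controlled for large $s$.
\end{lemma}
\begin{proof}
Take $Q=Q_\epsilon$ from Proposition \ref{blow}, with $\epsilon$ small, and the ball of Lemma \ref{cont}. Normalize $\pi_a=b_a=0$. We have $\hat\ph\le s'\sum\ph_i\pi_i$, and $\hat\ph(p)=s'\sum\ph_ib_i+o(s)$ because $p$ is good. Let $v\in H$ represent the image of $\pi-b$ in $W$. Then $\pi-b=v+(N\max_{i\in I}v_i/|J|)\sum_{j\in J}e_j$. Therefore $\sum\ph_i(\pi_i-b_i)\le(1+Nq)Q^*(\ph)Q(v)$, and $Q(v)\le C\sqrt\epsilon$.
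\end{proof}

\begin{lemma}\label{harm}
Let $(R,Q)$ be controlled. There is a harmonic map $h:B(p,R/2)\to H$ with $|dh|_Q\le C$ and $h_i=x_i$ for $i\notin J$. There is also a function $\Lambda\ge1$ on $B(p,R/4)$, with the mean of $\Lambda^{1/2}$ at most $C$, such that
\begin{equation}\label{close}
R^{-1}Q(x^{(j)}-h)+|dx^{(j)}-dh|_Q\le q\Lambda\qquad(j\in J).
\end{equation}
\end{lemma}
\begin{proof}
On $B(p,R)$ the $x_i$ are subharmonic and bounded above. Let $\tilde x_i$ be their least harmonic majorants, and put $v_i=\tilde x_i-x_i\ge0$. Then $v_i=0$ for $i\notin J$, and $\tilde f=s+\sum\tilde x_i$ is the least harmonic majorant of $f$. We have $x_i\le AR\nu$ for $i\in I$, and $R\nu\ge1$. So $f\le M:=CR\nu$, while $f(p)\ge-C$. By the Harnack inequalities, on $B(p,R/2)$,
\begin{equation}\label{vj}
|\tilde f|+R|d\tilde f|\le CR\nu,\qquad\sum v_j=\tilde f-f\le M-f,\qquad\text{the mean of }M-f\text{ is at most }CR\nu .
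\end{equation}
The least harmonic majorant $\sum\ph_i\tilde x_i$ of $\hat\ph$ exceeds its value at $p$ by at most $ARQ^*(\ph)$. So its gradient is at most $CQ^*(\ph)$. Fix $j_0\in J$ and put $h=\tilde x-\tilde fe_{j_0}$. Since $\ph_{j_0}|d\tilde f|\le CqQ^*(\ph)$, we get $|dh|_Q\le C$. Next,
$$x^{(j)}-h=\sum_{j'\in J}v_{j'}(e_j-e_{j'})+\tilde f\,(e_{j_0}-e_j).$$
So \eqref{close} holds with $\Lambda=C+\sum_j(v_j/R+|dv_j|)/\nu$. By the Caccioppoli inequality, the gradient of the superharmonic function $\min(v_j,TR\nu)$ has mean square at most $CT^2\nu^2$. Hence the fraction of $B(p,R/4)$ where $\Lambda>y$ is at most $C/T+CT^2/y^2$ for $1\leq T\le cy$. Take $T=y^{2/3}$.
\end{proof}

At almost every point we can use the chart of the smallest coordinate. There \eqref{close} bounds $g$ from below, and $\det g=1+o(1)$. So
\begin{equation}\label{pinch}
c(1+q\Lambda)^{-1}Q\le g\le C(1+q\Lambda)^{n-1}Q .
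\end{equation}
In particular $g\asymp Q$ at some point of $B(p,R/4)$.

For $i,j\ne a$ consider the holomorphic vector field
$$Y_{ij}=(1-z_j^N)z_i\partial_i-(1-z_i^N)z_j\partial_j-(z_i^N-z_j^N)z_a\partial_a .$$
It preserves $\prod z_k$ and $P$, so it is tangent to $X$. In every chart it equals $e_i-e_j+O(\mu)$, where $\mu=\sup_{B(p,R)}(|z_i|^N+|z_j|^N)$. All positive powers of $|Y_{ij}|$ are subharmonic, since $\mathrm{Ric}=0$. By \eqref{pinch} and the mean value inequality with a small exponent,
\begin{equation}\label{Y}
|Y_{ij}|\le C\big(Q(e_i-e_j)+\mu\ell(Q)\big)\quad\text{on }B(p,R/8).
\end{equation}
Now let $(r,Q')$ be another controlled pair, with $r\le R/8$. Evaluating $|dx_i|$ and $|Y_{ij}|$ at a point where $g\asymp Q'$, we obtain the monotonicity properties
\begin{equation}\label{mono}
Q'^*(x_i)\le CQ^*(x_i)\quad(i\notin J),\qquad Q'(e_i-e_j)\le CQ(e_i-e_j)+C\mu\big(\ell(Q)+\ell(Q')\big).
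\end{equation}
The constant does not depend on $R/r$. For $i,j\in J$ the last term is $O(e^{-cs})$.

\begin{lemma}\label{reg}
For every small $\delta>0$ there is $\eta>0$ such that the following holds for controlled pairs with $q\le\eta$. The constants $c,C$ do not depend on $\delta$.

{\rm(a)} If $z\in B(p,R/8)$ and $B(z,\delta R)$ is regular, then in its charts the left side of \eqref{close} is at most $\delta$ at $z$, and $g(z)\asymp Q$.

{\rm(b)} Every ball of radius $r\ge\delta R+C\ell$ in $B(p,R/8)$ contains a regular ball of radius $cr$, on which $h$ is at $Q$-distance at least $cr$ from the hyperplanes $x_i=x_{i'}$, $i,i'\in I$.

{\rm(c)} Suppose $\ell\le cR$. There is a union $Z$ of subspaces $\{x_i=x_{i'},\ x_j=x_{j'}\}$, with $i\ne i'$ in $I$ and $j\ne j'$ in $J$, such that for $z\in B(p,R/20)$
$$\dist_Q(h(z),Z)\ge\delta R+C\ell\quad\Longrightarrow\quad\rho(z)\ge c\min\big(\dist_Q(h(z),Z),R\big).$$
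\end{lemma}
\begin{proof}
(a) The map $x^{(j)}-h$ is harmonic on the regular ball. Apply the mean value inequality and the gradient estimate to it, and then use $\det g=1+o(1)$.

(b) Given $\delta'\ll\delta$, for small $\eta$ we have $q\Lambda\le\delta'$ on at least three quarters of each ball of radius $\delta'R$. At these points $|\nabla\ph(h)|\asymp Q^*(\ph)$, by \eqref{close} and \eqref{pinch}. By the gradient estimate $\ph(h)$ oscillates by at least $cr'Q^*(\ph)$ on every ball of radius $r'\ge2\delta'R$. Since $h$ is Lipschitz, we can pass to a ball of comparable radius on which $h$ is far from one of the hyperplanes, and repeat this for each of them. On the last ball $|x_i-x_{i'}|\ge cr/\ell$ for all $i\ne i'$ in $I$. So one term dominates $P$, and (ii) holds.

(c) Call a pair $j,j'\in J$ \emph{tied} at $z$ if $c_0|z_{j'}|\le|z_j|\le c_0^{-1}|z_{j'}|$. Suppose this happens at some $z\in B(p,R/10)$, and let $\varsigma$ be the transposition $(jj')$. Either $\varsigma z=z$, or the flow of $Y_{jj'}$ carries $z$ to $\varsigma z$ in bounded complex time. Indeed, the flow moves along the curve on which only $z_a,z_j,z_{j'}$ vary, with their product and the sum of their $N$-th powers fixed. The part of this curve in question is an annulus with coordinate $z_j$, which contains $\varsigma z$, and on it $Y_{jj'}\log z_j=1+o(1)$. By \eqref{Y} we get $\dist(z,\varsigma z)\le C\ell$.

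Choose $z'$ within $\delta'R$ of $z$ such that $q\Lambda\le\delta'$ at both $z'$ and $\varsigma z'$. We have $x^{(j')}\circ\varsigma=\varsigma x^{(j)}$, and $\varsigma$ is an isometry. Comparing differentials at the two points shows that the reflection $\varsigma$ of $H$ has bounded $Q$-norm. Comparing values then shows that $h(z)$ is within $C(\delta'R+\ell)$ of the hyperplane $x_j=x_{j'}$.

Define $Z$ using all pairs $i,i'$ and those pairs $j,j'$ that are tied somewhere in $B(p,R/10)$. The reflection $\varsigma$ is bounded and preserves $x_i-x_{i'}$. So the distance to $\{x_i=x_{i'},\ x_j=x_{j'}\}$ is at most $C$ times the sum of the distances to the two hyperplanes. Let $r=\min(\dist_Q(h(z),Z),R)$. Then $h(z)$ is at distance at least $cr$ either from all the hyperplanes $x_i=x_{i'}$, or from all the hyperplanes of tied pairs. In the first case (ii) holds on $B(z,c'r)$, as in (b). In the second case no pair is tied on $B(z,c'r)$, so (i) holds by connectedness.
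\end{proof}

The next lemma prevents the constants from deteriorating as we go down in scale. It resembles the construction of splitting maps by Cheeger and Colding \cite{CC}, with the Monge-Amp\`ere equation supplying the nondegeneracy.

\begin{lemma}\label{improve}
For every $\epsilon\in(0,1)$ and $K_0\ge20$ there are $K$ and $\eta$ with the following property. If $(R,Q)$ is controlled, $q\le\eta$, $\ell\le\eta R$ and $s$ is large, then there is a controlled pair $(r,Q')$ with
$$R/K\le r\le R/K_0,\qquad C^{-1}Q\le Q'\le CQ,\qquad|dh|_{Q'}\le1+\epsilon\ \text{ on }B(p,r).$$
Here $h$ is the map attached to $(R,Q)$, and $C$ does not depend on $\epsilon$ or $K_0$.
\end{lemma}
\begin{proof}
Let $\ph$ run over a fine finite net in the unit sphere of $Q^*$. By Bochner's formula $|\nabla\ph(h)|^2$ is subharmonic. Its supremum $M_\ph(r)$ over $B(p,r)$ is bounded and monotone in $r$. So, given $\epsilon'>0$, for large $K$ there is $r\in[R/K,R/K_0]$ with $\sum_\ph(M_\ph(4r)-M_\ph(r))\le\epsilon'$. By the weak Harnack inequality, the function
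$$\sum_\ph\big(M_\ph(4r)-|\nabla\ph(h)|^2\big)$$
has mean at most $C\epsilon'$ over $B(p,r)$. By Lemma \ref{reg}(b) and volume doubling, it is at most $C'\epsilon'$ at a point $z\in B(p,r)$ with $\rho(z)\ge cr$.

Define $Q'^*(\ph)=|\nabla\ph(h)|(z)$. By Lemma \ref{reg}(a) we have $Q'\asymp Q$. If the net is fine and $\epsilon'$ is small, then $|dh|_{Q'}\le1+\epsilon/2$ on $B(p,r)$. For small $\eta$ the differential $dh(z)$ is close to $dx^{(j)}(z)$, and $g(z)$ is nearly real by \eqref{real}. Since $\det g=1+o(1)$, multiplying $Q'$ by a factor close to $1$ makes it unimodular.

Finally, $\hat\ph=\sum\ph_ih_i+\ph_{j_0}\tilde f-\sum\ph_jv_j$. We have $v_j\ge0$, and $\sum v_j(p)\le CR\nu$ by \eqref{vj}. So on $B(p,r)$
$$\hat\ph-\hat\ph(p)\le2rQ'^*(\ph)+CqRQ^*(\ph)\le3rQ'^*(\ph)$$
for small $\eta$. The other conditions for a controlled pair also hold for small $\eta$.
\end{proof}

\begin{thm}\label{metric}
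Fix $\epsilon>0$. For large $s$ and all good points $p$ the following holds, with $\varrho=\rho(p)/s$.

{\rm(a)} $\ell(p)\le C\rho(p)$, and $g\asymp Q_p$ on $B(p,\rho(p)/2)$ in the chart $j(p)$.

{\rm(b)} $c\varrho^{\epsilon}|\cdot|\le Q_p\le C\varrho^{-\epsilon}|\cdot|$, and the Euclidean distance from $\Log p/s$ to $S'$ is at most $C\varrho^{1-\epsilon}$.

{\rm(c)} Suppose that $\varrho\to0$ and $\pi(p)\to b$ along a sequence. Then $b\in S$ and $q(Q_p)\to0$. Moreover there are numbers $T\to\infty$ and sets $Z$ as in Lemma \ref{reg}(c) with the following property. If $z\in B(p,T\rho(p))$ is the center of a regular ball of radius $\rho(p)/T$, then $g(z)=(1+o(1))Q_p$ in the charts of that ball. If in addition $z$ is good, then $\rho(z)\ge c\dist_{Q_p}(x^{(j)}(z),Z)$ for $j\in J$.
\end{thm}
\begin{proof}
It is enough to prove (a) and (b) along a subsequence of any given sequence, so let $\pi(p)\to b$. Suppose first that $\varrho\ge c$, which by Lemma \ref{cont} is the case if $b\notin S$. The coordinates $x_i$ of the chart are harmonic and at most $Cs$ on the regular ball, and at least $-Cs$ at $p$. So their gradients are bounded, and $g\asymp|\cdot|$ on the half ball. This gives (a) and (b). From now on $\varrho\to0$ and $b\in S$.

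\emph{Step 1: the iteration.} Choose $K_0$ large, in particular so that the constant $C$ of Lemma \ref{improve} is at most $K_0^\epsilon$. Start with a pair $(R_0,Q_0)$ from Lemma \ref{start}. Apply Lemma \ref{improve} repeatedly, as long as $\ell(Q_m)\le\eta R_m$. By \eqref{mono} we have $q(Q_m)\le Cq(Q_0)+o(1)$ for all $m$. So the hypothesis $q\le\eta$ persists if $q(Q_0)$ is small enough. Since $\ell\ge c$ for unimodular norms, the process stops at a level $M$, where $\ell(Q_M)\asymp R_M$. We may also apply \eqref{mono} to other pairs from Lemma \ref{start}, with $q$ as small as we like. This shows that
\begin{equation}\label{qzero}
q(Q_m)\to0\quad\text{whenever }R_m=o(s).
\end{equation}

\emph{Step 2: the last level.} Fix a small $\mu_0>0$, chosen before $K_0$. Call $i\ne a$ \emph{active} at level $m$ if $|z_i|^N>\mu_0$ somewhere on $B(p,R_m)$. Active indices lie in $I$. The transposition $(ia)$ acts in the chart $j$ by a reflection $v\mapsto v-x_i(v)r_i$, where $r_i\in H$ represents $e_i-e_a\in V/\R e_j$. We claim that for $i$ active at a level $m\ge1$,
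\begin{equation}\label{refl}
Q_m(r_i)\,Q_m^*(x_i)\le C .
\end{equation}
The choice of $j\in J$ does not matter here, because $q\le1$.

To see this, work with $(R,Q)=(R_{m-1},Q_{m-1})$. Since $i$ is active and $x_i(p)\le0$, the hyperplane $x_i=0$ passes within $CR/K_0$ of $h(p)$. Let $c_2$ be a small constant, and take $K_0\geq 1/c_2$. By Lemma \ref{reg}(b) there is $z\in B(p,c_2R)$ with $h(z)$ at distance at least $cc_2R$ from $Z$. As $Z$ has codimension two, some segment of length at most $Cc_2R$ joins $h(z)$ to the hyperplane $x_i=0$ and stays at distance at least $c_3R$ from $Z$. By Lemma \ref{reg}(a),(c), the differential $dh$ has a bounded right inverse over this segment. So the segment lifts to a path in $B(p,R/20)$. At its end $x_i=0$ and $\rho\ge cc_3R$, which is much larger than $\ell$ if $\eta$ is small. Moving along the fiber we reach a point with $z_i=1$ at which $g\asymp Q$. This point is fixed by the isometry $(ia)$, which proves \eqref{refl}.

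For $i'\ne i$ in $I\setminus\{a\}$ we have $x_{i'}(r_i)=1$. So by \eqref{refl} the numbers $Q_m^*(x_i)$ are comparable for all active $i$. Let $i_0$ be active at level $M$, and put $\theta_m=\ell(Q_m)Q_m^*(x_{i_0})$. Suppose that the levels $m'<m$ have the same active indices. The vectors $r_i$ for active $i$, together with $e_i-e_j$ for the other $i\ne a,j$, form a basis of $H$. Applying \eqref{refl} to the former and \eqref{mono} to the latter gives
$$\ell(Q_m)\le C/Q_m^*(x_{i_0})+C\ell(Q_{m'})+C\mu_0\ell(Q_m).$$
Absorb the last term and use \eqref{mono} for $x_{i_0}$. We get $\theta_m\le C+C\theta_{m'}$. The active set decreases with $m$, so it changes at most $N$ times. Consecutive $\theta_m$ are comparable and $\theta_0$ is constant. Hence $\theta_M\le C$.

Thus $|d\log z_i|\le C/\ell(Q_M)$ on $B(p,R_M/2)$ for every index active at level $M$. The remaining terms $z_i^N$, $i\ne a$, are at most $\mu_0$. Since $p$ is good, (ii) holds on a ball of radius $c\ell(Q_M)$. We conclude that $\rho(p)\ge cR_M$.

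\emph{Step 3: conclusion.} By Step 2, for every large constant $T'$ there is a level with $T'\rho(p)\le R_m\le KT'\rho(p)$. By \eqref{qzero}, Lemma \ref{reg} applies at this level with any fixed $\delta$. Part (a) of that lemma gives $g\asymp Q_m\asymp Q_p$ on $B(p,\rho(p)/2)$. This proves (a) and $q(Q_p)\to0$. The norms $Q_m$ and $Q_0$ differ by a factor at most $K_0^{\epsilon m}\le(R_0/R_m)^\epsilon$. Lemma \ref{reg}(c) gives $\dist_{Q_p}(x^{(j)}(p),Z)\le C\rho(p)$, and $Z\subset S'$. This proves (b).

For (c), fix $T$ and a small $\epsilon'$. If $T'$ is large, Lemma \ref{improve} applies at this level with $\epsilon'$ in place of $\epsilon$, and it gives $r\ge T\rho(p)$. At the points $z$ in question $|dx^{(j)}|_{Q'}\le1+\epsilon'+o(1)$. So the Hermitian matrix $g^{-1}$, in a $Q'$-orthonormal basis, has trace at most $n(1+\epsilon'+o(1))^2$ and determinant $1+o(1)$. Hence $g(z)=(1+O(\sqrt{\epsilon'}))Q'$ at all these points, including $p$. If $z$ is good, then $\ell(Q_m)\asymp\ell(z)\le C\rho(z)$ by (a), so Lemma \ref{reg}(c) gives the bound on $\rho(z)$. The choice of $j$ is irrelevant there, since $Q_m(x^{(j)}-x^{(j')})\le|f|\ell_J\le CqR_m$ at good points. Finally let $T\to\infty$ and $\epsilon'\to0$ slowly.
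\end{proof}

\begin{remark}
In particular the curvature of $g$ tends to zero uniformly on the set of good points, although this set meets the preimage of every stratum of the discriminant. Recall that the generic fibers have unit size in our normalization.
\end{remark}

\section{Special Lagrangian sections}

Fix $\lambda_0<\pi/(2\log n)$ and let $|\lambda|\le\lambda_0$. The positive real locus of $X_{|t|}$ is the exponential of the smooth convex hypersurface
$$\Sigma=\Big\{x\in V:\ \log\sum e^{Nx_i}-\sum x_i=s\Big\}\cong S^n .$$
Call an index $j$ \emph{low} at $x$ if $x_j\le\max x_i-s/(2N)$. The index of a smallest coordinate is low. On the part of $\Sigma$ where $j$ is low, the projection $x\mapsto x^{(j)}\in V/\R e_j$ is a coordinate.

Let $\kappa$ be a probability vector supported on low indices, and normalize $\max x_i=0$. The point
$$\iota(x,\kappa)=\exp\big((1+\ii\lambda)x+w\kappa\big)$$
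lies on $X$ provided that
\begin{equation}\label{w}
w=\log\sum e^{N(1+\ii\lambda)x_i+Nw\kappa_i}-(1+\ii\lambda)\log\sum e^{Nx_i}.
\end{equation}
In the first sum one term is $1$ and the low terms are $O(e^{-cs})$. There are at most $n$ other terms, each with real part at least $-e^{-\pi/(2\lambda_0)}$. So the real part of the sum is at least $1-ne^{-\pi/(2\lambda_0)}-o(1)>0$. We use the principal logarithm. Then \eqref{w} has a unique bounded solution, which is smooth in $(x,\kappa,\lambda)$ and vanishes for $\lambda=0$. Choose $c_0$ so small that all the points $\iota(x,\kappa)$ are good and $|w|<\log(1/c_0)$. We apply Theorem \ref{metric} with this $c_0$ and with $\epsilon=1/100$.

For $x\in\Sigma$ let $j=j(x)$ be the index of a smallest coordinate, and let $p(x)=\iota(x,e_j)$. We may take $j(p(x))=j$. Write $\rho,\ell,Q_x$ for the quantities attached to $p(x)$, and define the weight
$$m=(\ell/\rho)^{3/2},\qquad cs^{-3/2}\le m\le C .$$
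Let $\Sigma_x\subset\Sigma$ be the $Q_x$-ball of radius $c\rho$ about $x$ in the coordinate $x^{(j)}$, with $c$ small. By Theorem \ref{metric}(b), the index $j$ stays low on it. Estimates on $\Sigma_x$ are meant together with any fixed number of derivatives, measured by $Q_x$ on the scale $\rho$. The terms $o(\cdot)$ are uniform in $x$ and $\lambda$.

\begin{lemma}\label{model}
There is a smooth function $\kappa$ on $\Sigma$, depending smoothly on $\lambda$, such that $\iota(x)=\iota(x,\kappa(x))$ is an embedding and
$$\zeta^{(j)}\circ\iota=(1+\ii\lambda)x^{(j)}+o(m\rho)\quad\text{on each }\Sigma_x .$$
The quantities $\rho$, $\ell$, $Q$ vary by bounded factors on $\Sigma_x$.
\end{lemma}
\begin{proof}
For $x'\in\Sigma_x$ the point $\iota(x',e_j)$ has coordinate $(1+\ii\lambda)x'^{(j)}$, so it lies in $B(p(x),\rho/4)$. If the ball $B(p(x),\rho)$ is of type (i), the bound on $w$ shows that $j(x')=j$ on all of $\Sigma_x$.

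Suppose it is of type (ii). Set $z_a=1$, where $x_a$ is the largest coordinate of $x$. Harnack's inequality for $\log(|P|/c_0)>0$ bounds $P$ on the half ball, and hence bounds all the $z_i$. So the linear functions $x_i$, $i\ne a,j$, are bounded above on a $Q_x$-ball of radius $c'\rho$. This gives
$$c'\rho/\ell\le c'\rho\,Q_x^*(x_i)\le C+|x_i|$$
at its center. On the smaller ball $\Sigma_x$ it follows that all the terms with $i\ne a$ in \eqref{w} are $O(e^{-c\rho/\ell})$, with derivatives. The same then holds for $w$ and for $\log\sum e^{Nx_i}$, if $\kappa$ has bounded derivatives. Now in $H\otimes\C$
\begin{equation}\label{trans}
\zeta^{(j)}(\iota(x',\kappa))-(1+\ii\lambda)x'^{(j)}=w(\kappa-e_j),\qquad x'^{(j')}-x'^{(j)}=(e_j-e_{j'})\log\sum e^{Nx'_i}.
\end{equation}
We claim that $e^{-c\rho/\ell}Q_x(e_{j'}-e_j)=o(m\rho)$ whenever $j'=j(x')$ for some $x'\in\Sigma_x$. Along a sequence with $\rho/\ell\to\infty$ this is clear. Along a sequence with $\rho\asymp\ell$, Theorem \ref{metric}(b) gives $\rho=o(s)$. Then $j,j'\in J$, and $Q_x(e_{j'}-e_j)\le q\ell=o(\rho)$ by Theorem \ref{metric}(c).

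So in both cases $p(x')\in B(p(x),\rho/2)$, the transition maps between overlapping balls are close to the identity, and $\rho,\ell,Q$ are comparable on them. The usual Whitney construction gives a partition of unity $\chi_\beta$, with bounded overlaps and derivatives, supported in much smaller balls about points $x_\beta$. Put $\kappa=\sum\chi_\beta e_{j(x_\beta)}$. After decreasing $c$, the estimate follows from \eqref{trans}; in case (i) we have $\kappa=e_j$ and there is no error. The conditions we used on the support and the derivatives of $\kappa$ are convex, and they persist for nearby $\lambda$. So a partition of unity in $\lambda$ gives smooth dependence.

Suppose $\iota(x')$ is within $c''\rho$ of $p(x)$, with $c''$ small. Then $p(x')$ is within $2c''\rho$ of $p(x)$. By the same two cases, $\re\zeta^{(j)}(p(x'))$ differs from $x'^{(j)}$ by $o(\rho)$. So $x'\in\Sigma_x$, where $\iota$ is a graph. Hence $\iota$ is an embedding.
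\end{proof}

\begin{lemma}\label{error}
There is $\vartheta=n\arctan\lambda+o(s^{-3/2})$ such that the forms $\iota^*\omega$ and $\iota^*\im(e^{-\ii\vartheta}\Omega)$ are exact, and are $o(m)$ on each $\Sigma_x$.
\end{lemma}
\begin{proof}
The form $\omega$ is exact where all $z_i\neq0$. Its restriction to the plane $(1+\ii\lambda)\R^n$ is $\pm(1+\lambda^2)\im g$. This is $o(m)$ by \eqref{real} if $\rho/\ell\to\infty$, and by Theorem \ref{metric}(c) and interpolation if $\rho\asymp\ell$. On the same plane $\Omega$ has phase $\vartheta_0=n\arctan\lambda$, up to sign and up to $O(e^{-cs})$. By Lemma \ref{model}, $\iota^*\omega$ and $\iota^*\im(e^{-\ii\vartheta_0}\Omega)$ are $o(m)$. Orient $\Sigma$ by $\re(e^{-\ii\vartheta_0}\Omega)$, and let $\vartheta=\arg\int\iota^*\Omega$.

Let $\delta$ be the Euclidean distance from $x/s$ to $S'$. Theorem \ref{metric}(b) gives $m\le Cs^{-3/2}\delta^{-8/5}$. The induced volume is comparable with the Euclidean area of $\Sigma$, and $S'$ is a cone of codimension two. So the mean of $m$ is $O(s^{-3/2})$. Hence $\vartheta-\vartheta_0=o(s^{-3/2})$, which is $o(m)$ everywhere.
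\end{proof}

Give $\Sigma$ the metric $\iota^*g$. For a $1$-form $\gamma$ and a form $F$ of any degree, put
$$\|\gamma\|=\sup_x\,(m\rho)^{-1}|\gamma|_{C^{1,1/2}(\Sigma_x)},\qquad\|F\|'=\sup_x\,m^{-1}|F|_{C^{0,1/2}(\Sigma_x)},$$
with the H\"older norms taken on the scale $\rho$. The point of this choice is that $m\rho=\ell^{3/2}\rho^{-1/2}$ decays away from the discriminant, and grows more slowly than $1/\rho$ toward it.

\begin{lemma}\label{linear}
For large $s$ we have $\|\gamma\|\le C(\|d\gamma\|'+\|d{*\gamma}\|')$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence $s\to\infty$ with $\|\gamma\|=1$ and $\|d\gamma\|'+\|d{*\gamma}\|'\to0$. By the Schauder estimates there are points $x$ such that $|\gamma|\ge cm\rho$ on a ball of radius $c\rho$ about $x$. We rescale the metric so that $\rho(x)=1$, and we rescale $\gamma$ so that $|\gamma(x)|=1$. We pass to subsequences freely.

\emph{Case 1: $\rho(x)/s\to0$.} Use the coordinate $x^{(j)}$, centered at $x$, and identify $(H,Q_x/\rho(x))$ with Euclidean $\R^n$. By Theorem \ref{metric}(b) this coordinate covers any bounded set. The coordinates $x^{(j')}$, $j'\in J$, are $C^1$-close to it on such a set, by \eqref{trans} and $q\to0$. The sets $Z$ of Theorem \ref{metric}(c) stay at bounded distance from the origin. They converge to a nonempty finite union $Z_\infty$ of affine subspaces of codimension two.

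Follow a path in $\R^n\setminus Z_\infty$ that starts near the origin. As long as Theorem \ref{metric}(c) applies at the corresponding points of $\iota(\Sigma)$, they move with bounded speed and satisfy $\rho\ge c\dist(\cdot,Z_\infty)$. So it applies along the whole path. The set $\R^n\setminus Z_\infty$ is connected. Hence, locally uniformly on it, the induced metrics converge to a multiple of the Euclidean metric, and $\ell\le C\ell(x)$.

The forms converge to a nonzero form $\gamma_\infty$, which is closed and coclosed off $Z_\infty$ and satisfies $|\gamma_\infty|\le C\dist(\cdot,Z_\infty)^{-1/2}$. A cutoff at distance $r$ from $Z_\infty$ produces local errors $O(r^{2}r^{-1}r^{-1/2})$. So both equations hold weakly on all of $\R^n$. The components of $\gamma_\infty$ are then harmonic, and their means over large balls tend to zero. Thus $\gamma_\infty=0$, a contradiction.

\emph{Case 2: $\rho(x)\ge cs$.} By Theorem \ref{metric}(b), $\rho\asymp s$ over each compact subset of $\dD\setminus S'$. In the coordinates $x^{(j)}/s$ we obtain a limiting metric on $\dD\setminus S'$ and a nonzero closed and coclosed form $\gamma_\infty$. Let $\delta$ be the distance to $S'$. By the same theorem, lengths in this metric are Euclidean up to a factor $C\delta^{-1/50}$, its volume is comparable with the Euclidean one, and $|\gamma_\infty|\le C\delta^{-3/5}$ in either metric.

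Let $\chi_r$ be a cutoff at distance $r$ from $S'$. Then $\int|\gamma_\infty||d\chi_r|\to0$ as $r\to0$, in either metric. So $\gamma_\infty$ is weakly closed on the Lipschitz sphere $\dD$, and $\gamma_\infty=d\phi$. Testing the other equation against $\chi_r\arctan\phi$ gives $\int|d\phi|^2/(1+\phi^2)=0$. This is again a contradiction.
\end{proof}

\begin{thm}\label{main}
Let $n\ge2$ and $\lambda_0<\pi/(2\log n)$. For all large $s$ and all $\tau=s(1+\ii\lambda)$ with $|\lambda|\le\lambda_0$, the Ricci-flat hypersurface $X_{e^{-\tau}}$ contains a smooth embedded special Lagrangian sphere $L_\tau$, of phase $n\arg\tau+o(s^{-3/2})$. It lies in $(\C^*)^{n+1}$, depends smoothly on $\lambda$, and equals the positive real locus for $\lambda=0$. Over any compact subset of $\dD\setminus S$ and for large $s$, it meets each fiber transversally in one point.
\end{thm}
\begin{proof}
For a $1$-form $\gamma$ on $\Sigma$, apply the complex structure to the dual vector field, and let $\iota_\gamma$ be the Riemannian exponential of the result. Put
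$$\mathcal F(\gamma)=\big(\iota_\gamma^*\omega,\ \iota_\gamma^*\im(e^{-\ii\vartheta}\Omega)\big).$$
By Lemma \ref{error}, $\mathcal F$ takes values in pairs of exact forms, and $\|\mathcal F(0)\|'=o(1)$. As in \cite{Mc}, Cartan's formula shows that $D\mathcal F(0)$ is $\gamma\mapsto(-d\gamma,d{*\gamma})$, up to $o(1)$ in operator norm. Since $H^1(S^n)=0$, this operator is an isomorphism onto the pairs of exact forms. Its inverse is uniformly bounded by Lemma \ref{linear}. The metric and $\Omega$ have bounded derivatives on the scale $\rho$, and $m\le C$. So $\|D\mathcal F(\gamma)-D\mathcal F(0)\|\le C\|\gamma\|$ for $\|\gamma\|\le c$.

By the contraction principle $\mathcal F$ has a unique zero in a ball of fixed radius, and it satisfies $\|\gamma\|=o(1)$. It is smooth by elliptic regularity, and it is smooth in $\lambda$ by uniqueness and the implicit function theorem. For $\lambda=0$ the sphere $\iota(\Sigma)$ is the positive real locus. This is fixed by an antiholomorphic isometry, so $\mathcal F(0)=0$ and $\gamma=0$.

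Let $L_\tau=\iota_\gamma(\Sigma)$. The displacement from $\iota(\Sigma)$ is $o(\rho)$, with derivative $o(1)$. So near each $p(x)$ the image is still a single graph of bounded slope over the real part of the chart. This proves that $L_\tau$ is embedded, and it gives the statement on the fibers, because $\rho\asymp s$ and $\ell\asymp1$ over compact subsets of $\dD\setminus S$.

It remains to see that $P\ne0$ on $L_\tau$. This is clear in balls of type (ii). In a ball of type (i) we compare the displacement $o(m\rho)$ with the covectors $x_i$, $i\neq j$. Take a sequence as in Theorem \ref{metric}. If $\rho\ge cs$, the displacement is $o(1)$ in the Euclidean norm. Otherwise, Step 2 of that theorem gives a ball of type (ii) about $p(x)$ of radius $c\ell(Q_M)\asymp R_M$. Steps 1 and 3 give $\ell\le C(\rho/R_M)^{\epsilon}R_M$, so $m\rho\le CR_M$. In both cases $P$ stays nonzero along the displacement.
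\end{proof}

\begin{remark}
The special Lagrangian tori of \cite{L1} are $C^1$-small perturbations of our fibers. So $L_\tau$ also meets each of them once, over compact subsets of $\dD\setminus S$. The value $\pi/(2\log n)$ is not optimal. But the method needs some bound when $n\ge3$, because $1+e^{(1+\ii\lambda)x_1}+e^{(1+\ii\lambda)x_2}$ has real zeros for large $\lambda$. We do not know what happens to $L_\tau$ beyond that range.
\end{remark}

\section{Monodromy and mirror symmetry}

Fix $t$ with $|t|$ small, and write $t=e^{-\tau_0}$ with $|\im\tau_0|\le\pi$. After scaling the K\"ahler forms to a fixed class, Moser's argument along the circle $|t|=\mathrm{const}$ defines the monodromy. It is a symplectomorphism $\mathcal T$ of $X_t$, well defined up to Hamiltonian isotopy. Put $L_k=L_{\tau_0+2\pi\ii k}\subset X_t$.

\begin{cor}
For $|k|\le\lambda_0s/(2\pi)-1$, the Lagrangian $\mathcal T^k(L_0)$ is Hamiltonian isotopic to the embedded special Lagrangian sphere $L_k$. These spheres represent at least $cs$ different homology classes. If $\lambda_0$ is close enough to $\pi/(2\log n)$, their phases are $O(1/s)$-dense in $\R/\pi\Z$.
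\end{cor}
\begin{proof}
In Moser's trivialization the family $L_\tau$ is a Lagrangian isotopy. It is Hamiltonian because $H^1(S^n)=0$. By Theorem \ref{main} consecutive phases differ by an amount $\asymp1/s$, and the phase is determined by the homology class. Finally, $n\arctan(\pi/(2\log n))>\pi/2$.
\end{proof}

Let $\Gamma\subset\mathrm{PGL}_N$ be the group of diagonal matrices whose entries are $N$-th roots of unity. An element $\gamma\in\Gamma$ maps $X_t$ isometrically onto $X_{t\det\gamma}$, and it preserves the class of special Lagrangians.

\begin{cor}
For small $|t|$, the $N^{n+1}$ special Lagrangian spheres
$$\gamma L_{\tau_0+2\pi\ii k/N}\subset X_t,\qquad 0\le k<N,\quad\gamma\in\Gamma,\quad\det\gamma=e^{2\pi\ii k/N},$$
form a distinguished system of vanishing cycles of the pencil. They span the primitive part of $H_n(X_t,\mathbb Q)$. In particular $H_3$ of the Ricci-flat quintic $X_t$ is spanned over $\mathbb Q$ by embedded special Lagrangian spheres.
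\end{cor}
\begin{proof}
Let $X^\circ$ be the intersection of $X_t$ with $\mathbb T=(\C^*)^{n+1}$. It is the fiber over $1/t$ of the function $P/\prod z_i$ on $\mathbb T$. The closures of all the fibers meet the toric boundary strata transversally. The critical points are nondegenerate and form the $\Gamma$-orbit of $(1,\dots,1)$. The positive real locus is the vanishing cycle of this point along the ray $(N,\infty)$. So our spheres are the vanishing cycles along the paths that follow the circle of radius $1/|t|$ and then a ray to a critical value. These paths can be made disjoint away from their common starting point.

Up to homotopy, $\mathbb T$ is therefore obtained from $X^\circ$ by attaching cells along the spheres. Suppose that a class in $H^n(X_t,\mathbb Q)$ vanishes on all of them. Its restriction to $X^\circ$ has weight $n$ and comes from $H^n(\mathbb T)$, which is pure of weight $2n$. So the restriction is zero, and the class is a sum of Gysin images from $H^{n-2}$ of the smooth divisors $z_i=0$. By the Lefschetz theorem it is a multiple of a power of the hyperplane class, and it is zero if $n$ is odd.
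\end{proof}

We end with the interpretation, which was not used in the proofs. In a chart the model for $L_k$ is the graph $\theta=\lambda x$, and passing from $k$ to $k+1$ adds $2\pi x/s$ to $\theta$. This is the translation by a section that describes the monodromy in \cite{Z}. The transform of Leung, Yau and Zaslow \cite{LYZ} turns this graph into a line bundle on the dual fibration whose curvature is $\lambda$ times the K\"ahler form. That bundle solves the deformed Hermitian Yang-Mills equation with phase $n\arctan\lambda$, which is the phase found in Theorem \ref{main}. In homological mirror symmetry for Batyrev pairs \cite{GHHPS}, twists of the positive real locus likewise correspond to line bundles. Line bundles are expected to be stable near the large volume limit, so the conjecture of Thomas and Yau \cite{TY} predicts special Lagrangian representatives for these classes. Theorem \ref{main} supplies them, for degrees up to a fixed multiple of the K\"ahler parameter $s$ of the mirror.

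\end{document}
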